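# Every Infinity Axiom of PDL with Loops Defines an Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Propositional Dynamic Logic (PDL) loses the finite model property when the loop operator is added. We identify the single reason for this. Say that a program *settles* in a structure if from every world it can reach a strongly connected component that it cannot leave. In a finite structure every program settles. We prove that a formula has a finite model if and only if it has a model, of any size, in which every program settles. This holds for PDL with intersection and converse, which contains PDL with loops, and for its extension with conjunctive programs. Finitely many programs, computable from the formula, suffice. Thus a formula without finite models defines, in each of its models, a partial order without a maximal element.

It follows that every formula true in an ω-categorical structure without the strict order property, or in a Cayley graph of a torsion group, has a finite model. The proof also decides finite satisfiability for these logics. Finally, we show that in PDL with loops the weaker principle "every endless program has a cycle" does not suffice.

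## 1 Introduction

**PDL.** Propositional Dynamic Logic [12] is a modal logic whose modalities are indexed by regular expressions over actions and tests, called programs. Every satisfiable PDL formula has a finite model, so validity over finite structures is the same as validity.

**Extensions of PDL.** Danecki [8] studied the operator $\mathrm{loop}(\pi)$, which holds at the worlds that $\pi$ relates to themselves. Adding it and converse to PDL gives LCPDL. Program intersection gives the stronger logic ICPDL [13], and arbitrary conjunctive queries over programs give UCPDL⁺. The last logic is as expressive as the unary negation fragment of first-order logic with transitive closure [10]. Satisfiability is decidable for all three.

**Finite-model reasoning.** These logics contain *infinity axioms*, that is, satisfiable formulas without finite models. The standard one is $[r^*](\langle r\rangle\top\wedge\neg\mathrm{loop}(r^+))$. Here is another:

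$$\chi := [a^*]\big(\mathrm{loop}(a\,c\,\bar a)\wedge\neg\mathrm{loop}(c\,a^*)\big).$$

It asks every reachable world for two $a$-successors joined by a $c$-edge whose target cannot reach its source along $a$. This fails in any strongly connected component of $a$ that has no exit, and a finite model must contain a reachable one.

**Related work.** Even the decidability of finite satisfiability has been posed repeatedly as an open problem for these logics [4, 10, 11, 13]. The closest results are the following.

- Bednarczyk and Swoboda [4], our starting point, prove ExpTime-completeness for the fragment of LCPDL whose negated non-atomic loops have the form $\mathrm{loop}(\pi^+)$. They fold cactus-like models into finite ones.
- Bojańczyk [5] decides finite satisfiability for the two-way μ-calculus, which cannot express loops.
- Finite reasoning is also decidable for unary negation with transitive relations [9], and for entailment of conjunctive regular path queries over $\mathcal{ALC}$ [15]. See [4] for a recent extension of the latter by Gutowski.

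**Our motivation.** Behind the decision problem lies a structural question: which principles hold in finite structures, but not in all structures, as far as these logics can tell? For unary inclusion and functional dependencies, one family of cycle rules accounts for the whole difference [6]. We give an answer of this kind for dynamic logic.

**Our results.** A *sink* of a directed graph is a strongly connected component that no arc leaves. A program *settles* in a structure if, in the graph that it defines, a sink is reachable from every world.

**Theorem (Main result).** *Let $\mathcal L$ be ICPDL or UCPDL⁺. From an $\mathcal L$-formula $\varphi$ one can compute a finite set $\Pi_\varphi$ of $\mathcal L$-programs such that the following are equivalent:*

1. *$\varphi$ has a finite model;*
2. *$\varphi$ has a model in which every $\mathcal L$-program settles;*
3. *$\varphi$ has a model in which every program of $\Pi_\varphi$ settles.*

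So the finite validities are exactly the consequences of one schema, "every program settles". To our knowledge this is new even for formulas of PDL with loops. Decidability of finite satisfiability is a by-product, for which we claim no complexity bound.

The proof uses a game in which Eve assembles a model from finite blocks and Adam looks for an infinite strict chain. Section 4 contains the main new argument: a winning strategy for Adam yields programs that cannot all settle. Section 5 turns a winning strategy for Eve into a finite model.

Several ingredients come from earlier work. The states of Section 2 adapt automata constructions from [10, 13]. Folding a regular tree along bounded counters is Bojańczyk's idea [5], also used in [4]. Our records are a form of latest appearance record [14], and the way we peel off minimal states recalls the ranks of [17]. Unwanted cycles are removed with the Herwig–Lascar theorem [16], which strengthens the Ribes–Zalesskii theorem [19] and is closely related to Ash's theorem [2] (see [1, 3]). The description of rational sets by coset products goes back to Pin and Reutenauer [18].

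*The proofs of three technical lemmas are in the appendix.*

## 2 Preliminaries

**Syntax.** We work over Kripke structures with propositions $P$ and actions $e$. Formulas and programs of UCPDL⁺ are given by

$$\varphi ::= P\mid\top\mid\neg\varphi\mid\varphi\wedge\varphi\mid\mathrm{loop}(\pi),\qquad \pi ::= e\mid\bar e\mid\varphi?\mid\star\mid\pi\cup\pi\mid\pi\circ\pi\mid\pi^*\mid C[x,y].$$

Here $\bar e$ is the converse of $e$, and $\star$ relates all pairs of worlds. We write $\pi(a,b)$ when $\pi$ relates $a$ to $b$.

A *conjunctive program* $C[x,y]$ is a finite set of atoms $\rho(s,t)$, where $\rho$ is a program and $s,t$ are variables. It relates $a$ to $b$ if some assignment with $x\mapsto a$ and $y\mapsto b$ satisfies all atoms. We assume $x\ne y$, and $s\neq t$ in every atom. This loses nothing, since $\top?$ expresses equality.

The diamond $\langle\pi\rangle\psi$ abbreviates $\mathrm{loop}(\pi\circ\psi?\circ\star)$. ICPDL allows only the conjunctive programs $\pi\cap\rho:=\{\pi(x,y),\rho(x,y)\}[x,y]$, and LCPDL allows none. We include $\star$ in all three logics. The programs of each logic are closed under converse, up to equivalence.

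A program is *positive* if its tests are among $P?$, $\top?$ and $(\neg\top)?$. Homomorphisms preserve positive programs.

> **Proviso.** Until Section 6 we fix $\mathcal L\in\{\text{ICPDL},\text{UCPDL}^+\}$ and an $\mathcal L$-formula $\varphi$.

**Normal form.** Take a proposition $P_\psi$ for every subformula $\psi$ of $\varphi$, with $P_\psi:=\psi$ when $\psi$ is a proposition. For every subformula $\mathrm{loop}(\pi)$, let $\pi^\flat$ be the positive program obtained by replacing each outermost test $\psi?$ of $\pi$ by $P_\psi?$. Let $\mathcal P$ consist of the programs $\pi^\flat$ and their subprograms.

From now on the signature consists of the actions of $\varphi$ and the propositions $P_\psi$. A structure is *faithful* if each $P_\psi$ holds exactly where $\psi$ does. Every model of $\varphi$ has a faithful expansion.

**States.** The next lemma equips each program with states, as for an automaton.

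**Lemma 2.1.** *For every $\pi\in\mathcal P$ one can compute a finite set $Q_\pi$, states $\mathrm{in},\mathrm{out}\in Q_\pi$, and positive $\mathcal L$-programs $\pi_{p,q}$ for $p,q\in Q_\pi$, with the following properties. The program $\pi_{\mathrm{in},\mathrm{out}}$ is equivalent to $\pi$. In every structure, the relation*

$$(a,p)\le(b,q)\ :\Longleftrightarrow\ \pi_{p,q}(a,b)$$

*is a preorder.*

Let $Q$ be the disjoint union of all the $Q_\pi$ together with a *mirror copy* of each, on which the preorder is reversed. A *configuration* is a pair $(a,q)$ of a world and a state in $Q$. Configurations from different parts of $Q$ are incomparable. We write $c<c'$ if $c\le c'$ and $c'\not\le c$.

**Types and letters.** The *type* of a world $a$ records its propositions and the preorder on $\{a\}\times Q$. The *letter* of a pair $(a,b)$ records the two types and the preorder on $\{0,1\}\times Q$ obtained by reading $0$ as $a$ and $1$ as $b$. There are finitely many types and letters.

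## 3 Blocks: A Game for Assembling Models

Let $k\ge3$ bound the number of variables of every conjunctive program occurring in the programs $\pi_{p,q}$.

**Definition 3.1 (Block).** A *block* is a finite structure of treewidth at most $k$ with a set of *marked* worlds, one of which is the *root* $r$, such that:

- **(B1)** At each marked world the propositions $P_\psi$ respect $\top$, $\neg$ and $\wedge$. Moreover, $P_{\mathrm{loop}(\pi)}$ holds there iff $\mathrm{loop}(\pi^\flat)$ does.
- **(B2)** If $P_{\mathrm{loop}(\pi)}$ holds at $r$, then $\mathrm{loop}(\pi^\flat)$ holds at $r$ already in the substructure induced by the marked worlds.

The *menu* of a block is the set of letters of the pairs $(r,w)$ with $w$ marked.

Only marked worlds will survive in the finite model. The unmarked ones serve to witness further facts, such as a way back from $w$ to $r$.

**Lemma 3.2.** *For every world $u$ of a faithful structure $\mathfrak M$ there is a block whose root has the type of $u$, and each of whose menu letters is the letter of some pair $(u,w)$ in $\mathfrak M$.*

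**Trees of blocks.** A *tree of blocks* is a union of blocks satisfying two conditions. First, the bipartite incidence graph between blocks and worlds is a tree. Second, a world shared by several blocks has the same type in each of them. A world lies *between* $a$ and $b$ if it is on the path from $a$ to $b$ in the incidence tree, endpoints included.

**Lemma 3.3.** *The following hold in a tree of blocks.*

- **(a)** *If $(a,p)\le(b,q)$ and $t$ lies between $a$ and $b$, then $(a,p)\le(t,s)\le(b,q)$ for some state $s$.*
- **(b)** *On the configurations of each block, the preorder of the tree coincides with the preorder of that block.*

**The game.** In the game $\mathcal G_\varphi$, Eve first chooses a type containing $P_\varphi$. In a round at type $\tau$ she offers the menu of a block whose root has type $\tau$, and she loses if there is no such block. Adam picks a letter from the menu. The next round is played at the second type of that letter.

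An infinite play produces letters $\beta_0\beta_1\cdots$. A *thread* is a sequence of states $(q_t)_{t\ge t_0}$ such that $(0,q_t)\le(1,q_{t+1})$ in $\beta_t$ for all $t\ge t_0$. Its step at time $t$ is *strict* if $(0,q_t)<(1,q_{t+1})$. A thread is *bad* if it has infinitely many strict steps. Adam wins an infinite play iff it has a bad thread.

The arena is computable. Positive programs are definable in monadic second-order logic, so "is a block with menu $S$" is a monadic second-order property of finite structures of treewidth at most $k$. Satisfiability of such properties is decidable [7].

The winning condition is ω-regular. By the Büchi–Landweber theorem [20], one player has a finite-memory winning strategy, and both the winner and the strategy are computable.

We prove the following, which contains the main result.

**Theorem 3.4.** *Conditions 1–3 of the main result are each equivalent to:*

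4. *Eve wins $\mathcal G_\varphi$.*

The implications 1 ⇒ 2 ⇒ 3 are immediate. Section 4 defines $\Pi_\varphi$ and proves 3 ⇒ 4. Section 5 proves 4 ⇒ 1. The theorem gives the following procedure.

> **Deciding finite satisfiability**
> 1. Compute the states and the programs $\pi_{p,q}$ (Lemma 2.1).
> 2. Compute the menus of blocks.
> 3. Solve $\mathcal G_\varphi$, and answer Yes iff Eve wins.

**Corollary 3.5.** *Finite satisfiability is decidable for LCPDL, ICPDL and UCPDL⁺.*

## 4 Completeness: Programs That Cannot All Settle

If Eve wins, put $\Pi_\varphi:=\emptyset$. For the rest of this section, suppose that Adam wins, and fix a finite-memory winning strategy for him.

**Records.** For a letter $\beta$ and $X\subseteq Q$, put

$$\beta(X):=\{q' \mid (0,q)\le(1,q')\text{ in }\beta\text{ for some }q\in X\}.$$

A *record* is a list of distinct non-empty subsets of $Q$. To update a record by $\beta$:

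1. replace each entry $X$ by $\beta(X)$;
2. append all singletons, in a fixed order;
3. erase the empty entries, and all but the first occurrence of each repeated entry.

If $\beta(X)$ is non-empty, its position in the new record is at most the old position of $X$.

Let $D$ be the following finite graph. Its vertices are the triples (type, memory state, record) that arise in plays consistent with Adam's strategy, starting from the empty record. For each menu that Eve can offer at a vertex, there is an edge labelled by Adam's answer and leading to the updated triple. Every infinite path of $D$ is a suffix of a play won by Adam, and so has a bad thread.

**Running the strategy in a structure.** Let $\mathfrak M$ be faithful. A *node* is a pair $(u,d)$, where $u$ is a world and $d$ is a vertex of $D$ with the same type as $u$.

Let $e$ be an edge from $d$ to $d'$ labelled $\beta$. There is an *$e$-arc* from the node $(u,d)$ to the node $(w,d')$ if

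$$(u,p)\le(w,q)\text{ in }\mathfrak M\quad\text{whenever}\quad(0,p)\le(1,q)\text{ in }\beta.$$

The arc is *exact* if $\beta$ is the letter of $(u,w)$. By Lemma 3.2, every node has an exact outgoing arc: consider Adam's answer to the menu that the lemma provides.

Exactness involves negated programs, but being an arc does not. The $e$-arcs are defined by an intersection of $\star$ with programs $\pi_{p,q}$ and their converses, placed between two tests for types. Replacing each $P_\psi$ by $\psi$ turns this into an $\mathcal L$-program in the original signature.

For a set $E$ of edges, an *$E$-arc* is an $e$-arc with $e\in E$. By Kleene's theorem, for every $E$ and $d$ there is an $\mathcal L$-program $\gamma_{E,d}$ that relates $u$ to $w$ iff the node $(w,d)$ is reachable from the node $(u,d)$ along $E$-arcs. It does not depend on $\mathfrak M$. We let $\Pi_\varphi$ be the set of all these programs.

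**Lemma 4.1.** *Suppose that all programs of $\Pi_\varphi$ settle in $\mathfrak M$. Then, for every $E$, the graph of $E$-arcs has a sink reachable from any given node.*

*Proof.* For a node $\nu$, let $R(\nu)$ be the set of vertices of $D$ that occur in nodes reachable from $\nu$. Move to a reachable node $(u,d)$ for which $R$ is minimal under inclusion. All nodes reachable from $(u,d)$ have the same set $R$, so each of them can reach a node with second component $d$.

Since $\gamma_{E,d}$ settles, we can move on to a node $(v,d)$ with $v$ in a sink of $\gamma_{E,d}$. Every node reachable from $(v,d)$ reaches some $(w,d)$, and from there it returns to $(v,d)$. ∎

**Lemma 4.2.** *If Adam wins, then in every model of $\varphi$ some program of $\Pi_\varphi$ does not settle.*

*Proof.* Suppose that all of them settle in a faithful model $\mathfrak M$ of $\varphi$.

*Step 1: a minimal set of edges.* Call a pair $(E,Z)$ *viable* if $Z$ is a non-empty set of nodes, no $E$-arc leaves $Z$, and every node of $Z$ has an exact outgoing $E$-arc. Some world satisfies $\varphi$, so nodes exist, and the set of all edges together with the set of all nodes is viable.

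Choose a viable pair with $E$ minimal. By Lemma 4.1 we may shrink $Z$ to a sink of the $E$-arcs, and the pair remains viable. Every $e\in E$ has an exact arc starting in $Z$, because otherwise $(E\setminus\{e\},Z)$ would be viable.

As $Z$ is strongly connected, some closed walk in $E$ uses every edge of $E$. Repeat it to obtain an infinite path

$$d_0\xrightarrow{\beta_0}d_1\xrightarrow{\beta_1}\cdots.$$

This path has a bad thread $(q_t)_{t\ge t_0}$, and we may assume $t_0\ge1$.

*Step 2: persistent entries.* For $j\ge t_0$ put $X^j_j:=\{q_j\}$ and $X^j_{t+1}:=\beta_t(X^j_t)$. The set $X^j_t$ contains $q_t$, so it is an entry of the record of $d_t$. Its position never increases with $t$. Hence from some time $T_j$ on, the position has a constant value $i$.

Fix $j$, and write $X(d)$ for the $i$-th entry of the record of $d$. Every edge of $E$ is used after time $T_j$. Therefore $X(d')=\beta(X(d))$ for every edge $d\xrightarrow{\beta}d'$ of $E$.

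*Step 3: minimal states.* A state is *minimal* in $X^j_t$ if no member of $X^j_t$ is strictly below it in the type of $d_t$. We claim:

> **(∗)** Let $t\ge T_j$ and $q\in X^j_t$. Let $(0,q)\le(1,q')$ in $\beta_t$, where $q'$ is minimal in $X^j_{t+1}$. Then this step is not strict, and $q$ is minimal in $X^j_t$.

For $(u,d)\in Z$, let $Y(u,d)$ be the upward closure of $\{u\}\times X(d)$ among all configurations of $\mathfrak M$. If there is an $E$-arc from $(u,d)$ to $(w,d')$, then $Y(w,d')\subseteq Y(u,d)$, by Step 2 and the definition of an arc. Since $Z$ is strongly connected, all these closures are one and the same set $Y$.

By Step 1, the edge used at time $t$ has an exact arc from $(u,d_t)$ to $(w,d_{t+1})$ inside $Z$. The set $Y$ is the upward closure of $\{w\}\times X^j_{t+1}$, so $(w,q')$ is minimal in $Y$. Moreover, $(u,q)\in Y$ and $(u,q)\le(w,q')$. Hence $(w,q')\le(u,q)$, and by exactness the step is not strict. It also follows that $(u,q)$ is minimal in $Y$, so $q$ is minimal in $X^j_t$. This proves (∗).

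*Step 4: descent.* The thread takes a strict step at some time $j'-1\ge T_j$. By (∗), the state $q_{j'}$ is not minimal in $X^j_{j'}$. By (∗) and induction on $t\ge j'$, the subset $X^{j'}_t$ of $X^j_t$ contains no minimal element of $X^j_t$. So $X^{j'}_t\subsetneq X^j_t$ for all $t\ge j'$.

Steps 2 and 3 apply to $j'$ as well, so we can repeat this $|Q|$ times. For large $t$ we obtain $|Q|+1$ strictly nested non-empty subsets of $Q$, a contradiction. ∎

This proves 3 ⇒ 4.

## 5 Soundness: From a Winning Strategy to a Finite Model

Suppose that Eve wins. Her finite-memory strategy has finitely many *modes*. Each mode determines the current type and the menu to offer, and we fix a block with that menu. Each marked world $w$ of this block determines a next mode, namely the one reached when Adam picks the letter of $(r,w)$.

Start with the block of the initial mode. At every marked non-root world, attach by its root a fresh copy of the block of that world's mode, and repeat. The result is a tree of blocks $\mathfrak T$.

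**Lemma 5.1.** *There is a bound on the length of strict chains of configurations in $\mathfrak T$.*

*Proof.* Consider a downward path of blocks $B_0,B_1,\dots$ with roots $r_0,r_1,\dots$, and configurations $c_i$ at consecutive roots $r_i$ with $c_i\le c_{i+1}$. By Lemma 3.3(b), their states form part of a thread in a play consistent with Eve's strategy.

At most $b:=|Q|\cdot(\text{number of modes})$ of these steps are strict. Otherwise two strict steps start in the same mode and state. Repeating the segment between them forever would give a play won by Adam.

Now take a long strict chain in $\mathfrak T$. Say that a configuration is *hosted* by the topmost block containing its world. Let $n$ bound both the number of children of a block and the number of configurations that it hosts.

Walk down from the initial block. At each step, enter the child whose subtree hosts the most remaining members of the chain, and discard all other members. If $m$ members remain before a step, at least $(m-n)/n$ remain after it. So, for a long chain, many steps discard something. Choose one discarded member at each such step.

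By the Erdős–Szekeres theorem, a long subsequence of the chosen members is monotone along the chain. Passing to mirror states if necessary, we obtain $x_1<\dots<x_\ell$ and $i_1<\dots<i_\ell$, with $\ell$ as large as we wish. Here $x_j$ is hosted in the subtree of $B_{i_j}$ but not in that of $B_{i_j+1}$.

The roots $r_{i_j+1},\dots,r_{i_{j+1}}$ lie, in this order, between the worlds of $x_j$ and $x_{j+1}$. Lemma 3.3(a) gives configurations $c_i$ at $r_i$ with

$$x_j\le c_{i_j+1}\le\dots\le c_{i_{j+1}}\le x_{j+1}.$$

For $1<j<\ell-1$ we have $c_{i_j}\le x_j<x_{j+1}\le c_{i_{j+1}+1}$. Using every second $j$, we find at least $(\ell-3)/2$ strict steps among the $c_i$. Hence $\ell\le 2b+3$, which bounds the length of the chain. ∎

**Folding.** Let the *height* $h(c)$ of a configuration of $\mathfrak T$ be the length of the longest strict chain ending in $c$. Within every block we have:

- **(H)** If $c\le c'$, then $h(c)\le h(c')$. If moreover the heights are equal, then $c'\le c$.

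The *colour* of a marked world $w$ consists of its mode and the function $q\mapsto h(w,q)$. By Lemma 5.1 there are finitely many colours. For each colour choose one world of that colour, and take a copy of the block rooted at it, together with its heights.

Form a finite bipartite multigraph. On one side are the chosen blocks. On the other side are the colours and the unmarked worlds of the chosen blocks. Each world $w$ of a chosen block contributes one edge from that block. The edge leads to the colour of $w$ if $w$ is marked, and to $w$ itself otherwise. Let $G$ be the component containing the colour of the initial root.

The universal cover of $G$ is the incidence tree of a tree of blocks $\mathfrak U$, since a colour determines a type. The fundamental group $F$ of $G$ is a finitely generated free group. It acts freely on $\mathfrak U$ by automorphisms, with finitely many orbits.

A colour also determines heights. So the heights lift to an $F$-invariant function on the configurations of $\mathfrak U$ satisfying (H). Every marked world of $\mathfrak U$ is the root of some block.

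A *coset product* is a subset $g_0H_1g_1\cdots H_ng_n$ of $F$, where $g_i\in F$ and the $H_i$ are finitely generated subgroups.

**Lemma 5.2.** *For all configurations $c,c'$ of $\mathfrak U$, the set $\{g\in F\mid c\le gc'\}$ is a finite union of coset products.*

*Proof.* It suffices to consider representatives $c_1,\dots,c_m$ of the orbits of configurations. Draw an arc from $i$ to $j$ labelled $g$ whenever $c_i\le gc_j$ and the worlds of these two configurations share a block. There are finitely many arcs, because $\mathfrak U$ is locally finite and the action is free. By Lemma 3.3, $c_i\le gc_j$ holds iff $g$ is the product of the labels along some path from $i$ to $j$.

By (H), heights are constant on each strongly connected component. So, again by (H), an arc inside a component with label $g$ has a reverse arc with label $g^{-1}$. The closed paths at $i$ therefore give a subgroup $H_i$. It is finitely generated, being an image of the fundamental group of a finite graph. The paths from $i$ to a vertex of the same component give a coset of $H_i$.

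A path uses each arc between different components at most once. Grouping the paths by the sequence of such arcs gives the claim. ∎

**Removing unwanted cycles.** We use the following result.

**Theorem 5.3 (Herwig and Lascar [16, Theorem 3.3]).** *Let $H_1,\dots,H_n$ be finitely generated subgroups of a finitely generated free group. Consider a finite system of equations of the forms $xH_i=ygH_i$ and $xH_i=gH_i$, with unknowns $x,y$ and constants $g$. If it has no solution, then there are subgroups $K_i\supseteq H_i$ of finite index such that the system with each $H_i$ replaced by $K_i$ has no solution.*

Below, $N$, $N_1$ and $K$ denote normal subgroups of $F$ of finite index. "For all small $K$" means "for all $K$ contained in a suitable such subgroup".

**Corollary 5.4.** *Consider a finite system of constraints $x^{-1}y\in C$, where each $C$ is a finite union of coset products. There is an $N$ such that the system is solvable whenever it is solvable with every $C$ replaced by $CN$.*

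*Proof.* We may assume that each $C$ is a single product: treat the finitely many choices separately and intersect the resulting subgroups. With new unknowns $z_l$, the constraint $x^{-1}y\in g_0H_1g_1\cdots H_ng_n$ becomes

$$z_1H_1=xg_0H_1,\qquad z_{l+1}H_{l+1}=z_lg_lH_{l+1}\ \ (1\le l<n),\qquad y\{1\}=z_ng_n\{1\}.$$

If this system is solvable, any $N$ works. Otherwise apply Theorem 5.3, and take $N$ inside all the $K_i$. A solution of the relaxed constraints would give a solution modulo the $K_i$, so there is none. ∎

Let $\mathfrak U/K$ be the finite structure whose worlds are the orbits $Ka$, and whose relations are the images of those of $\mathfrak U$.

**Lemma 5.5.** *Let $\pi\in\mathcal P$ and let $N$ be given. For all small $K$, if $\pi(Ka,Kb)$ holds in $\mathfrak U/K$, then $\pi(a,nb)$ holds in $\mathfrak U$ for some $n\in N$.*

*Proof.* We use induction on $\pi$. For actions, their converses, tests and $\star$, any $K\subseteq N$ works. Union is immediate.

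For composition and Kleene star, take $K\subseteq N$ small enough for the immediate subprograms. A sequence of steps from $Ka_i$ to $Ka_{i+1}$ gives steps from $a_i$ to $n_ia_{i+1}$ in $\mathfrak U$, with $n_i\in N$. Translate the $i$-th step by $n_0\cdots n_{i-1}$. The translated steps form a sequence from $a_0$ to an $N$-translate of the last world.

Let $\pi=C[x,y]$. Fix representatives of the $F$-orbits of worlds. Choose a representative $a_v$ for each variable $v$, and choose a coset $gN$. Consider the following system in unknowns $g_v$:

$$g_x^{-1}g_y\in gN,\qquad g_s^{-1}g_t\in\{f\in F\mid\rho(a_s,fa_t)\}\quad\text{for each atom }\rho(s,t).$$

The subgroup $N$ is finitely generated, so by Lemma 5.2 this system has the form required by Corollary 5.4. There are finitely many such systems. Take $N_1\subseteq N$ that works for all of them, and take $K$ small enough that the induction hypothesis holds for $N_1$ and every $\rho$.

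Suppose that $v\mapsto Kg_va_v$ witnesses $\pi(Ka,Kb)$, where $a=g_xa_x$ and $b=g_ya_y$. By the induction hypothesis and the normality of $N_1$, the elements $g_v$ solve the relaxed system for $g:=g_x^{-1}g_y$. So the system itself has a solution $(g'_v)$.

Multiplying on the left, we may assume $g'_x=g_x$. Then $g'_y\in g_yN=Ng_y$. The assignment $v\mapsto g'_va_v$ witnesses $\pi(a,nb)$ for some $n\in N$. ∎

**Lemma 5.6 (Soundness).** *If Eve wins, then $\varphi$ has a finite model.*

*Proof.* Let $a$ be a marked world of $\mathfrak U$ at which $P_{\mathrm{loop}(\pi)}$ fails. By (B1) and Lemma 3.3(b), the set $C:=\{g\mid\pi^\flat(a,ga)\}$ does not contain $1$. Apply Lemma 5.2 and Corollary 5.4 to the single constraint $x^{-1}x\in C$. This gives $N$ with $C\cap N=\emptyset$.

Translating $a$ conjugates $C$, and there are finitely many orbits. So one $N$ works for all such $a$ and $\pi$. By Lemma 5.5 we can now choose $K$ such that, for all of them, $\mathrm{loop}(\pi^\flat)$ fails at $Ka$ in $\mathfrak U/K$.

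Let $\mathfrak N$ be the substructure of $\mathfrak U/K$ induced by the orbits of marked worlds. We show by induction that each subformula $\psi$ holds in $\mathfrak N$ exactly where $P_\psi$ does. The Boolean cases follow from (B1).

For $\psi=\mathrm{loop}(\pi)$, the induction hypothesis shows that $\pi$ and $\pi^\flat$ agree in $\mathfrak N$. If $P_\psi$ holds at $Ka$, take a block rooted at $a$. Its marked part contains the required loop by (B2), and it maps homomorphically into $\mathfrak N$. If $P_\psi$ fails at $Ka$, there is no such loop in $\mathfrak U/K$, and hence none in $\mathfrak N$.

Finally, $P_\varphi$ holds at the worlds with the colour of the initial root. So $\mathfrak N$ is a finite model of $\varphi$. ∎

This proves 4 ⇒ 1 and completes the proof of Theorem 3.4.

## 6 Consequences: Orders, Torsion and Cycles

**Corollary 6.1.** *A UCPDL⁺ formula $\varphi$ has no finite model iff some formula of first-order logic with transitive closure defines, in every model of $\varphi$, a non-empty strict partial order without a maximal element.*

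*Proof.* Such an order forces the model to be infinite. Conversely, suppose that $\varphi$ has no finite model. In a given model, let $\gamma$ be the first program of $\Pi_\varphi$ that does not settle. Consider the worlds from which no sink of $\gamma$ is reachable, and order them by $\gamma^*(x,y)\wedge\neg\gamma^*(y,x)$. This set is non-empty and has no maximal element. Since $\Pi_\varphi$ is finite, one formula with a case distinction works in all models. ∎

The main result also produces finite models from infinite structures that come with no finite approximation.

**Corollary 6.2.** *A UCPDL⁺ formula has a finite model if it is true at some world of either of the following:*

1. *an ω-categorical structure without the strict order property;*
2. *a Cayley graph of a group in which every element has finite order, with each proposition constant.*

*Proof.* In the first case, every program defines an automorphism-invariant relation, which is first-order definable by ω-categoricity. A program that does not settle would give a definable preorder with an infinite strict chain. That is the strict order property.

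In the second case, each action is of the form $\{(g,gs)\mid s\in S\}$, so all programs are invariant under left multiplication. Hence $\pi^*=\{(g,gm)\mid m\in M\}$ for a submonoid $M$. A submonoid of a torsion group is a subgroup, so $\pi^*$ is symmetric and $\pi$ settles. ∎

The second case includes infinite simple torsion groups, which have no non-trivial finite quotients.

The standard infinity axiom suggests a simpler principle than settling:

$$[\pi^*]\langle\pi\rangle\top\to\langle\pi^*\rangle\mathrm{loop}(\pi^+).\tag{Cyc}$$

Within PDL with loops, this principle is too weak.

**Proposition 6.3.** *The formula $\chi$ of Section 1 has no finite model, but it has a model in which (Cyc) holds everywhere for every LCPDL program $\pi$.*

*Proof.* The first claim was shown in Section 1. A *shape* is one of the following:

- the triangle with $a$-edges $u\to v$ and $u\to w$, and a $c$-edge $v\to w$;
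- a simple cycle spelling $z^3$, for a non-empty word $z$ over $\{a,\bar a,c,\bar c\}$.

Start with one world. At every world, for every shape and every position in it, attach countably many fresh copies of the shape at that position, and repeat. Leave all propositions and all other actions empty. The automorphism group of the resulting structure is transitive, so every formula has a constant truth value.

The triangles give $\mathrm{loop}(a\,c\,\bar a)$. Suppose that a closed walk spells $ca^i$. Every edge lies on exactly one simple cycle, so the walk crosses all edges of any one shape the same net number of times. It crosses exactly one $c$-edge, so the shape containing that edge does not spell a cube. If the shape is a triangle, the walk must cross $u\to w$ backwards, which it cannot do. So $\chi$ holds.

Let $\pi$ be an LCPDL program with $\langle\pi\rangle\top$ true. Its tests are constant. So $\pi$ contains the relation defined by some word $z$ over $\{a,\bar a,c,\bar c,\star\}$. If $z$ is empty or contains $\star$, it relates every world to itself. Otherwise $z^3$ does. Either way $\mathrm{loop}(\pi^+)$ holds everywhere, and (Cyc) follows. ∎

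## 7 Conclusions

For PDL with intersection and converse, and for its extension with conjunctive programs, the whole difference between finite and arbitrary models is that in finite models programs settle. Three limits should be noted. The sets $\Pi_\varphi$ use intersection even when $\varphi$ is an LCPDL formula, and we do not know whether LCPDL programs would suffice. We have not analysed the complexity of $\mathcal G_\varphi$, so the ExpTime bound of [4] for its fragment is not subsumed. Finally, we treat Kripke structures only, and leave the corresponding characterisation for guarded negation over higher arities [11] untreated.

## A Appendix for Section 2

### A.1 Proof of Lemma 2.1

We define the states and the preorder by induction on $\pi$.

**Basic programs.** For $e$, $\bar e$ and $P?$, take two states $\mathrm{in}$ and $\mathrm{out}$. The preorder consists of equality and the pairs $(a,\mathrm{in})\le(b,\mathrm{out})$ with $\pi(a,b)$. For $\star$, take a single state $\mathrm{in}=\mathrm{out}$ and the total relation.

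**Regular operators.** Take disjoint copies of the state sets of the immediate subprograms, and fresh states $\mathrm{in}$ and $\mathrm{out}$. Add the usual ε-transitions of Thompson's construction. These enter a subprogram only at its state $\mathrm{in}$ and leave it only at its state $\mathrm{out}$.

The preorder is generated by the preorders of the subprograms and by the *links* $(a,p)\le(a,q)$, one for each world $a$ and each ε-transition from $p$ to $q$. Chains from $\mathrm{in}$ to $\mathrm{out}$ then define exactly $\pi$. Kleene's theorem gives the programs $\pi_{p,q}$.

**Conjunctive programs.** Let $\pi=C[x,y]$ have variable set $V$. An atom *crosses* $U\subseteq V$ if exactly one of its variables is in $U$. A state is a pair $(U,f)$, where $U\subseteq V$ and $f$ assigns a state of $Q_\rho$ to each atom $\rho(s,t)$ crossing $U$.

We put $(a,(U,f))\le(b,(U',f'))$ iff $U\subseteq U'$ and some assignment $\eta$ of worlds to $U'\setminus U$ satisfies the following condition. Let $\alpha=\rho(s,t)$ be any atom whose variables are neither both in $U$ nor both outside $U'$. Then $c_s\le c_t$ in the preorder of $\rho$, where

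$$c_v:=\begin{cases}(a,f(\alpha))&\text{if }v\in U,\\(b,f'(\alpha))&\text{if }v\notin U',\\(\eta(v),\mathrm{in})&\text{if }v=s\in U'\setminus U,\\(\eta(v),\mathrm{out})&\text{if }v=t\in U'\setminus U.\end{cases}$$

Reflexivity is clear. For transitivity through a middle state $(U',f')$, take the union of the two assignments. For an atom crossing $U'$, the two required inequalities meet in the same configuration and compose. Every other relevant atom is covered by one of the two conditions.

The state $\mathrm{in}$ is $(\{x\},f)$, where $f(\alpha)$ is $\mathrm{in}$ if $x$ is the first variable of $\alpha$, and $\mathrm{out}$ otherwise. The state $\mathrm{out}$ is $(V\setminus\{y\},f')$, with $f'$ defined in the same way from $y$. Then $\pi_{\mathrm{in},\mathrm{out}}$ is equivalent to $\pi$.

Each $\pi_{p,q}$ is empty or is a conjunctive program over programs already constructed. If $\pi$ is an intersection, then $V=\{x,y\}$. In that case each non-empty $\pi_{p,q}$ is $\star$, or an intersection of such programs or of their converses, possibly composed with $\star$ on either side. So the construction stays within ICPDL. ∎

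## B Appendix for Section 3

### B.1 Proof of Lemma 3.2

Let $\pi$ be a positive program whose conjunctive programs have at most $k$ variables, and let $\pi(a,b)$ hold in $\mathfrak M$. A *witness* is a finite structure with terminals $a',b'$ such that:

- $\pi(a',b')$ holds in it;
- it has a homomorphism to $\mathfrak M$ sending $a',b'$ to $a,b$, and each world carries exactly the propositions of its image;
- it has a tree decomposition with bags of size at most $k$, one of which contains both terminals.

Witnesses exist, by induction on $\pi$. For a conjunctive program, use one bag for the variables and attach witnesses for the atoms. For composition and Kleene star, take a sequence of worlds $a'=m_0,\dots,m_l=b'$, use the bags $\{a',m_i,m_{i+1}\}$, and attach witnesses for the steps. When an attached witness has equal terminals, we identify two worlds of a common bag, which preserves the decomposition.

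For each subformula $\mathrm{loop}(\pi)$ true at $u$, take a witness for $\pi_{\mathrm{in},\mathrm{out}}^\flat(u,u)$. Glue all their terminals to a single root $r$, and add $r$ to every bag. Identify with $r$ every world that is mapped to $u$. Mark all worlds obtained so far, and let $\eta$ be the homomorphism to $\mathfrak M$. Condition (B2) holds by construction.

Next, let $w$ be marked. For every true inequality between two configurations at $u$ or $\eta(w)$, attach a witness along the corresponding worlds among $r$ and $w$, leaving its other worlds unmarked. This never identifies $r$ with a world $w\ne r$, since then $\eta(w)\neq u$. With $r$ in every bag, the bags have size at most $k+1$, so the treewidth is at most $k$.

The whole structure maps homomorphically to $\mathfrak M$, so each of its inequalities holds in $\mathfrak M$. Conversely, we have added all inequalities of $\mathfrak M$ on $\{u,\eta(w)\}$. Hence $(r,w)$ has the letter of $(u,\eta(w))$. Condition (B1) follows because $\mathfrak M$ is faithful. ∎

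### B.2 Proof of Lemma 3.3

Both claims transfer to mirror states, so we prove them for each $Q_\pi$, by induction on $\pi$.

**Part (a).** We may assume $t\ne a,b$, so that $a$ and $b$ share no block. For actions and tests there is then nothing to prove, and $\star$ is trivial.

For a regular operator, the inequality is a chain of links and of inequalities for subprograms. The world $t$ lies between two consecutive worlds of the chain, and we split that step by the induction hypothesis.

For a conjunctive program, let $\eta$ witness $(a,(U,f))\le(b,(U',f'))$. Let $U''$ consist of $U$ and those $v\in U'\setminus U$ for which $t$ does not lie between $a$ and $\eta(v)$. If an atom $\alpha$ crosses $U''$, then $t$ lies between the worlds of its two configurations. The induction hypothesis splits its inequality at $t$ and gives a state $f''(\alpha)$. The state $(U'',f'')$ is as required.

**Part (b).** An inequality of a block $B$ holds in the tree, because inclusion is a homomorphism. For the converse, consider an inequality of the tree between two configurations of $B$.

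Tests and $\star$ are immediate. An edge between distinct worlds of $B$ belongs to $B$, because the incidence graph is a tree. A self-loop is recorded in the type.

The other two cases use a common reduction. We assign the parts of a proof of the inequality to blocks, and consider the subtree of the incidence tree spanned by these blocks and $B$. If it is not just $B$, it has a leaf block $B'\ne B$. Let $t$ be the neighbour of $B'$ in the subtree, and let $B''$ be the next block on the way to $B$. We move the parts assigned to $B'$ into $B''$, which shrinks the subtree. In the end everything is assigned to $B$.

*Regular operators.* By (a) and the induction hypothesis, the chain can be refined so that each step holds within one block. Assign each step to such a block. A maximal run of steps assigned to $B'$ starts and ends at $t$. It therefore yields an inequality of $B'$ between two configurations at $t$. This is part of the type of $t$, so it also holds in $B''$, and we use it in place of the run. When all steps are assigned to $B$, transitivity in $B$ finishes the argument.

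*Conjunctive programs.* Assign each variable of $U'\setminus U$ to a block containing its value. Let $W$ be the set of variables assigned to $B'$. For every atom $\alpha$ crossing $W$, part (a) splits its inequality at $t$, with some state $g(\alpha)$.

By the induction hypothesis, the pieces with both ends in $B'$ hold in $B'$. Together they show that

$$(t,(\emptyset,\emptyset))\le(t,(W,g))$$

holds in $B'$. This is again part of the type of $t$, so it holds in $B''$, and gives new values for $W$ in $B''$. Composing with the remaining pieces of the crossing atoms shows that the new assignment is valid.

When all variables have values in $B$, the induction hypothesis shows that the inequalities for all atoms hold in $B$. Hence so does the given inequality. ∎
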